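\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\C{\mathbb{C}}\def\F{\mathbb{F}}\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}\def\QQ{\mathcal{Q}}\def\fl{\mathfrak{l}}\def\eps{\varepsilon}
\def\SL{\mathrm{SL}}\def\ord{\mathrm{ord}}\def\La{L^{\mathrm{alg}}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{Central values of twisted cuspidal $L$-functions modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of even weight $k$ and level $N$. Let $\fl$ be a prime of its coefficient field at which the residual representation is irreducible, of residue characteristic $\ell\nmid N$ with $\ell\geq\max(7,k-1)$. We prove that the algebraic part of $L(f\otimes\chi,1/2)$ is indivisible by $\fl$ for $\gg X^{2-\eps}$ Dirichlet characters $\chi$ of conductor at most $X$. The exponent $2$ is optimal; Lee and Sun had obtained the exponent $1$ in weight two. The proof combines a rigidity property of additive twists modulo $\fl$ with the recent Poisson--Dirichlet law for shifted primes. As an application we obtain many twists with trivial Iwasawa invariants at a prescribed prime.
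\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the reduction modulo a fixed prime of the central values $L(f\otimes\chi,1/2)$, where $f$ is a holomorphic newform and $\chi$ ranges over Dirichlet characters. By the Birch--Stevens formula these values are Fourier transforms of additive twists of the $L$-function of $f$. In weight two the additive twists are modular symbols.

Mazur and Rubin \cite{MaRu} studied the statistics of modular symbols in order to predict how often twisted central values vanish. Petridis and Risager \cite{PeRi} proved that modular symbols are Gaussian on average over the denominator, and Nordentoft \cite{No} extended this to every even weight. Over $\C$ the vanishing question is now settled for characters of large order. Extending work of Rohrlich \cite{Ro} and Chinta \cite{Ch}, Pa\c{s}ol and \c{T}urca\c{s} \cite[Theorem 5]{PaTu} showed that $L(f\otimes\chi,1/2)\neq0$ when $\chi$ has large conductor $n$ and order above $n^{3/4+\eps}$.

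It is non-vanishing modulo a prime that governs Selmer groups and Iwasawa invariants, and much less is known about it. Stevens \cite{St} and Ash and Stevens \cite{AsSt} showed that non-vanishing twists exist. In weight two, Lee and Sun \cite[Theorem D]{LeSu} used residual equidistribution of modular symbols (see also \cite{CoNo}) to obtain $\gg X$ characters of modulus $n\leq X$. Their statement allows a loss in the valuation when the prime divides $\varphi(n)$. The whole family has $\asymp X^2$ members. We raise the exponent from $1$ to $2-\eps$, in every even weight.

\subsection{Statement of results}
Let $f=\sum_{n\geq1}a_f(n)e(nz)\in\mathcal{S}_k(\Gamma_0(N))$ be a newform of even weight $k=2w+2$ with coefficient field $K$. Let $\fl$ be a prime of $K$ above $\ell$, with local ring $\OO\subset K$ and residue field $\F$. We call $\fl$ \emph{admissible} if $\ell\nmid 2N$, $\ell\geq k-1$, and the Galois representation $\overline\rho$ of $f$ modulo $\fl$ is irreducible. All but finitely many primes are admissible \cite[Theorem 2.1]{Ri2}.

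Fix a parity $\kappa\in\{\pm1\}$. Let $\mathcal{F}(X)$ be the set of primitive characters $\chi$ with $\chi(-1)=\kappa$ whose conductor $n\leq X$ is prime to $N$. For these we put
\begin{equation}\label{alg}
\La(f,\chi):=\frac{w!\,n^{w}\,\tau(\overline\chi)\,L(f\otimes\chi,1/2)}{(-2\pi i)^{w+1}\,\Omega}.
\end{equation}
Here $\Omega$ is the cohomological period recalled in Section \ref{background}. These numbers are integral over $\OO$. Our main result is the following.

\begin{thm}\label{main}
Let $\fl$ be admissible with $\ell\geq7$. Then for every $\eps>0$ and all large $X$,
$$\#\{\chi\in\mathcal{F}(X)\mid \La(f,\chi)\text{ is a unit at some prime above }\fl\}\geq X^{2-\eps}.$$
In particular, at least $X^{2-\eps}$ of the values $\La(f,\chi)$ are not divisible by $\fl$.
\end{thm}

One may also fix a place $\lambda$ of $\overline\Q\subset\C$ above $\fl$ and consider
$$\mathcal{N}_\lambda(X):=\#\{\chi\in\mathcal{F}(X)\mid \La(f,\chi)\text{ is a $\lambda$-adic unit}\}.$$

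\begin{thm}\label{place}
Let $\eps>0$.
\begin{enumerate}[(i)]
\item If $\fl$ is admissible and $\ell\geq7$, then $\mathcal{N}_\lambda(X)\geq X^{3/2-\eps}$ for all large $X$.
\item Under the Generalized Riemann Hypothesis for Dedekind zeta functions, the exponent in \textup{(i)} can be replaced by $2-\eps$.
\item Unconditionally, for all $\ell$ outside a finite set depending on $f$ and $\eps$, and all $\lambda\mid\ell$, we have $\mathcal{N}_\lambda(X)\geq X^{2-\eps}$ for arbitrarily large $X$.
\end{enumerate}
\end{thm}

\begin{remark}
One expects $\mathcal{N}_\lambda(X)\sim\#\mathcal{F}(X)$. We fall short of this, and we do not obtain a positive proportion. Nor do we prove the conjecture of Mazur and Rubin on residual equidistribution for individual denominators \cite[Conjecture B]{LeSu}.
\end{remark}

\begin{remark}
Theorems \ref{main} and \ref{place} use the Poisson--Dirichlet law for the prime factors of $q-1$, from the recent preprint \cite{OA}. It is stated as Theorem \ref{PD} below. The condition $\ell\geq7$ serves only to find primes $q\not\equiv1\bmod\ell$ among those supplied by that law.
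\end{remark}

\subsection{Twists with a prescribed prime in the conductor}
Both theorems are deduced from the following result. It applies to individual primes and does not depend on \cite{OA}.

\begin{thm}\label{single}
Let $\fl$ be admissible and $\lambda\mid\fl$. There is a constant $C=C(N,\ell)$ with the following property. Let $q>C$ be a prime with $q\not\equiv1\bmod\ell$, and let $H\subset\F_q^\times$ be a subgroup of index at most $q^{1/6}/2$. Then there is a character $\chi\in\mathcal{F}(Cq)$ of conductor divisible by $q$, whose component at $q$ is non-trivial on $H$, such that $\La(f,\chi)$ is a $\lambda$-adic unit.
\end{thm}

\subsection{An application to Iwasawa invariants}
Suppose that $f$ is ordinary at $\fl$. Let $\mathcal{L}_\lambda(f,\chi)$ be the branch of the cyclotomic $\ell$-adic $L$-function passing through $\La(f,\chi)$. It is a power series with $\lambda$-integral coefficients \cite{MTT}, and following Greenberg one expects its $\mu$-invariant to vanish. See He and Yan \cite{HeYa} for the primes $2$ and $3$ in weight two, and for a conditional result at other primes.

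\begin{cor}\label{iwasawa}
Let $\fl$ be admissible and ordinary for $f$, with $\ell\geq7$, and let $\eps>0$. For large $X$ there are at least $X^{3/2-\eps}$ characters $\chi\in\mathcal{F}(X)$ for which $\mathcal{L}_\lambda(f,\chi)$ is a unit, so that both of its Iwasawa invariants vanish. Under the Generalized Riemann Hypothesis there are at least $X^{2-\eps}$.
\end{cor}

\section{Method of proof}
Suppose that $q-1=mp$ with $p$ prime and $m$ a small power of $q$. Theorem \ref{single}, applied to the subgroup of order $p$, gives a non-vanishing twist of order divisible by $p$. This twist has almost $q$ Galois conjugates. A positive proportion of the primes $q$ have this shape, and summing over them gives Theorem \ref{main}.

If Theorem \ref{single} fails, then the additive twists at fractions $b/(cq)$ are invariant modulo $\fl$ under $H$, for a bounded set of cofactors $c$. The contradiction is reached in four steps.
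\begin{enumerate}
\item Such an additive twist is attached to a pair of cusps. Its invariance says that a function on $\PP^1(\F_q)$ is invariant under a large subgroup of the torus fixing these cusps.
\item A quadrilateral of cusps gives a linear relation between four such functions, belonging to four different tori.
\item By Weil's bound the relation is an identity in three independent variables. This forces each function to be constant away from its two cusps.
\item This constancy contradicts Ihara's lemma.
\end{enumerate}
The new point is the use of several tori in steps (2) and (3). The other ideas are known. The choice of cofactors by Dirichlet's theorem and the reduction to weight two modulo $\ell$ come from \cite{St,AsSt}. The group-theoretic proof of Ihara's lemma is that of \cite{Ri}, and He and Yan \cite{HeYa} apply the congruence subgroup property to symbols with prime power denominators. Spreading non-vanishing along Galois orbits is the method of \cite{Ro,Ch} and, modulo a prime, of Washington \cite{Wa}. For quantitative results on Dirichlet $L$-values modulo a prime, see Burungale and Sun \cite{BuSu}.

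Section \ref{background} collects what we need about additive twists. Section \ref{rigidity} proves the rigidity statement, Section \ref{central} the three theorems, and Section \ref{application} the corollary.

\section{Background: additive twists modulo $\fl$}\label{background}
From now on $\fl$ is admissible.

\subsection{Periods}
For $r\in\Q$, let $L(f,r,s)$ be the analytic continuation of $\sum_n a_f(n)e(nr)n^{-s}$. For $R\in\Z[z]$ of degree at most $k-2$, put
$$I(r,R):=\frac1{2\Omega}\left(\int_r^{i\infty}f(z)R(z)\,dz+(-1)^w\kappa\int_{-r}^{i\infty}f(z)R(-z)\,dz\right),$$
and set $I(\infty,R):=0$. By the theorems of Manin and Shimura \cite{Ma,Sh}, we may choose $\Omega\in\C^\times$ so that all $I(r,R)$ lie in $\OO$ and at least one is a unit. This fixes $\Omega$ up to $\OO^\times$.

The modularity of $f$ gives, for $\gamma=\sm abcd\in\Gamma_0(N)$ and $x,y\in\PP^1(\Q)$,
\begin{equation}\label{modular}
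I(\gamma x,1)-I(\gamma y,1)=I(x,(cz+d)^{k-2})-I(y,(cz+d)^{k-2}).
\end{equation}
For a prime $t\nmid N$ we also have the Hecke relation
\begin{equation}\label{hecke}
a_f(t)I(r,1)=t^{k-2}I(tr,1)+\sum_{j\bmod t}I\Big(\frac{r+j}{t},1\Big).
\end{equation}

\subsection{The Birch--Stevens formula}
For $b\in(\Z/n\Z)^\times$ put
$$J_n(b):=I\Big(\frac bn,(nz-b)^w\Big)
=\frac{w!\,n^w}{(-2\pi i)^{w+1}\Omega}\cdot\frac{L(f,b/n,k/2)+\kappa L(f,-b/n,k/2)}2.$$
For a character $\chi$ modulo $n$, let $S(\chi):=\sum_b\overline\chi(b)J_n(b)$. This vanishes unless $\chi(-1)=\kappa$. If $\chi$ has parity $\kappa$ and is primitive, then $S(\chi)=\La(f,\chi)$. Hence $\La(f,\chi)$ is integral over $\OO$, and
\begin{equation}\label{galois}
\sigma\big(\La(f,\chi)\big)=\La(f,\sigma\circ\chi)\qquad\text{for }\sigma\in\mathrm{Gal}(\overline\Q/K).
\end{equation}
More generally, let $n$ be squarefree and prime to $N$, and let $\chi$ of parity $\kappa$ be induced by the primitive character $\chi^*$ modulo $n^*$. Then \cite[Proposition 6.1]{No} reads
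\begin{equation}\label{BS}
S(\chi)=\La(f,\chi^*)\prod_{\substack{t\mid n/n^*\\ t\text{ prime}}}\big(a_f(t)-t^w\chi^*(t)-t^w\overline{\chi^*}(t)\big).
\end{equation}

\subsection{Reduction to a scalar symbol}
A \emph{symbol} for a subgroup $\Gamma\subset\SL_2(\Z)$ is a map $F:\PP^1(\Q)\to\F$ such that
$$F(\infty)=0,\qquad F(\gamma r)=F(r)+F(\gamma\infty)\quad(\gamma\in\Gamma,\ r\in\PP^1(\Q)).$$
Then $\phi_F(\gamma):=F(\gamma\infty)$ is a homomorphism $\Gamma\to\F$. We call $F$ \emph{Eisenstein} if it is constant on the orbits of some principal congruence subgroup.

Write $[r]\in\F$ for the reduction of $I(r,1)$. Put
$$M:=N\ell^2,\qquad D:=\begin{cases}1&\text{if }k=2,\\ \ell&\text{if }k\geq4.\end{cases}$$

\begin{lemma}\label{scalar}
The map $F(r):=[r+1/D]$ is a symbol for $\Gamma_1(M)$, and it is not Eisenstein.
\end{lemma}
\begin{proof}
By (\ref{modular}), $[\,\cdot\,]$ is a symbol for $\Gamma_1(N\ell)$. Conjugation by $\sm1{1/D}01$ maps $\Gamma_1(M)$ into $\Gamma_1(N\ell)$, which gives the first claim. For the second it suffices to show that $[\,\cdot\,]$ is not Eisenstein.

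We first check that $[\,\cdot\,]$ is not identically zero. Otherwise (\ref{modular}) gives $I(r,(cz+d)^{k-2})\in\fl$ for all $r$ and all bottom rows $(c,d)$ of $\Gamma_0(N)$. Since $\ell\nmid N$ and $\ell>k-2$, these powers span the polynomials of degree at most $k-2$ modulo $\ell$. This contradicts the choice of $\Omega$.

Now suppose that $[\,\cdot\,]$ is constant on the orbits of $\Gamma(M')$. We may assume $N\ell\mid M'$. Let $t\equiv1\bmod M'$ be prime, and take the representatives $j$ in (\ref{hecke}) divisible by $M'$. Every cusp on the right of (\ref{hecke}) is then $\Gamma(M')$-equivalent to $r$. Thus $(a_f(t)-2)[r]=0$ for all $r$, and so $a_f(t)\equiv2\bmod\fl$.

By Chebotarev's theorem, $\overline\rho$ is unipotent on the normal subgroup $\mathrm{Gal}(\overline\Q/\Q(\mu_{M'}))$. This subgroup therefore fixes a non-zero vector, and by irreducibility it acts trivially. Hence $\overline\rho$ has abelian image and preserves the two eigenlines of complex conjugation, a contradiction.
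\end{proof}

\section{Symbols invariant under a multiplicative subgroup}\label{rigidity}
In this section $\Gamma=\Gamma_1(M)$. We call a positive integer \emph{good} if it is $1$ or a prime congruent to $-1$ modulo $M$. If $q$ is a prime not dividing $c$, we regard $\F_q^\times$ as the subgroup $\{1\}\times\F_q^\times$ of $(\Z/cq\Z)^\times$.

\begin{prop}\label{rigid}
There is a constant $C_0=C_0(M)$ with the following property. Let $q>C_0$ be a prime and let $H\subset\F_q^\times$ have index $m\leq q^{1/6}/2$, with $\ell\nmid m$. Let $F$ be a symbol for $\Gamma$. Suppose that for every good $c\leq C_0$ the function
$$(\Z/cq\Z)^\times\to\F,\qquad b\mapsto F\Big(\frac b{cq}\Big)$$
is invariant under $H$. Then $F$ is Eisenstein.
\end{prop}

\subsection{A finite configuration of cusps}
The cusps in $\Gamma\infty$ are the reduced fractions $x=a/c$ with $(a,c)\equiv(1,0)\bmod M$. Those in $\Gamma0$ are the reduced fractions $y=b/d$ with $d\equiv1\bmod M$. We allow negative denominators, so these congruences fix the signs. The integer
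$$\Delta(x,y):=ad-bc\equiv1\bmod M$$
is $\Gamma$-invariant. We call $(x,y)\in\Gamma\infty\times\Gamma0$ an \emph{edge} if $\Delta(x,y)=1$ or $-\Delta(x,y)$ is a positive prime. In both cases $|\Delta(x,y)|$ is good. The edges with $\Delta=1$ are exactly the $\Gamma$-translates of $(\infty,0)$.

\begin{lemma}\label{config}\leavevmode
\begin{enumerate}[(i)]
\item The group $\Gamma$ has a finite generating set $\Sigma$, containing $T=\sm1101$, such that $(\infty,\gamma0)$ is an edge for every $\gamma\in\Sigma$.
\item For distinct $y,y'\in\Gamma0$ there are infinitely many $z\in\Gamma\infty$ such that $\Delta(z,y)=1$ and $(z,y')$ is an edge.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with any finite generating set containing $T$, and let $\gamma=\sm abcd$ belong to it. We have $\Delta(\infty,\gamma T^j0)=cj+d$. If $c=0$ this equals $1$. If $c\neq0$, Dirichlet's theorem gives $j$ such that $-(cj+d)$ is a positive prime, and we replace $\gamma$ by $\gamma T^j$. This proves (i).

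For (ii) we may assume $y=0$ and $y'=b/d$ with $b\neq0$. The cusp $z=1/(Mj)$ has $\Delta(z,0)=1$ and $\Delta(z,y')=d-Mbj$. Since $(d,Mb)=1$, Dirichlet's theorem applies again.
\end{proof}

Put $Y:=\{0\}\cup\{\gamma0\mid\gamma\in\Sigma\}$, which contains $0$ and $1$. For each ordered pair of distinct $y,y'\in Y$, fix a cusp $z=z(y,y')\neq\infty$ as in Lemma \ref{config}(ii). Consider the finite set consisting of $\infty$, $Y$ and all these $z$. We choose $C_0>\max(M,7)$ larger than the absolute value of the determinant of any two of its members.

For the rest of this section let $q,H,F$ be as in Proposition \ref{rigid}. Write $\bar x\in\PP^1(\F_q)$ for the reduction of a cusp $x$. Distinct cusps of our finite set have distinct reductions.

\subsection{Hecke translates}
For $P\in\PP^1(\F_q)$ choose an integer matrix $g_P$ of determinant $q$, congruent to $\sm1*0q$ modulo $M$, whose kernel modulo $q$ is the line $P$. We take $g_a=\sm1{-a}0q$ for $0\leq a<q$. We take $g_\infty=s\sm q001$, where $s\in\SL_2(\Z)$ is congruent to $\sm{q^{-1}}00q$ modulo $M$.

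Two such matrices with the same kernel have the same row lattice, so they differ on the left by an element of $\Gamma$. In particular $g_{\gamma P}\gamma\in\Gamma g_P$ for $\gamma\in\Gamma$. Therefore
$$\Phi_P(x,y):=F(g_Py)-F(g_Px)$$
satisfies
\begin{equation}\label{equiv}
\Phi_{\gamma P}(\gamma x,\gamma y)=\Phi_P(x,y)\qquad(\gamma\in\Gamma).
\end{equation}
Put $G:=\F_q^\times/H$.

\begin{lemma}\label{torus}
Let $(x,y)$ be an edge with $|\Delta(x,y)|\leq C_0$. Let $\xi$ be a M\"obius function over $\F_q$ with its pole at $\bar x$ and its zero at $\bar y$. For $P\neq\bar x,\bar y$, the value $\Phi_P(x,y)$ depends only on the class of $\xi(P)$ in $G$.
\end{lemma}
\begin{proof}
Two choices of $\xi$ differ by a constant factor, so the choice does not matter. By (\ref{equiv}) we may assume that $x=\infty$. Write $y=b/c$ in lowest terms with $c=|\Delta(x,y)|$. For $a\in\F_q\setminus\{\bar y\}$ we have
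$$\Phi_a(\infty,y)=F\Big(\frac{b-ac}{cq}\Big).$$
The numerator is congruent to $b$ modulo $c$, whatever $a$ is. By hypothesis the value thus depends only on the class of $\xi(a)=b-ac$ in $G$.
\end{proof}

\subsection{The quadrilateral relation}
Let $y,y'\in Y$ be distinct and $z=z(y,y')$. For every $P$ we have
\begin{equation}\label{quad}
\Phi_P(\infty,y)-\Phi_P(z,y)=\Phi_P(\infty,y')-\Phi_P(z,y'),
\end{equation}
since both sides equal $\Phi_P(\infty,z)$.

\begin{lemma}\label{constant}
Each of the four terms in \textup{(\ref{quad})} is constant as a function of $P$, away from the reductions of its own two cusps.
\end{lemma}
\begin{proof}
For $a\in\F_q\setminus\{\bar y,\bar y',\bar z\}$, let $\alpha,\beta,\zeta\in G$ be the classes of $a-\bar y$, $a-\bar y'$ and $a-\bar z$. Lemma \ref{torus} expresses the four terms through functions $A,B,A',B':G\to\F$, and (\ref{quad}) becomes
\begin{equation}\label{pex}
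A(\alpha)-B(\alpha/\zeta)=A'(\beta)-B'(\beta/\zeta).
\end{equation}

We claim that every triple $(\alpha,\beta,\zeta)\in G^3$ occurs. If $\chi_1,\chi_2,\chi_3$ are characters of $G$, not all trivial, then Weil's bound \cite[Theorem 11.23]{IwKo} gives
$$\Big|\sum_{a\neq\bar y,\bar y',\bar z}\chi_1(a-\bar y)\chi_2(a-\bar y')\chi_3(a-\bar z)\Big|\leq2\sqrt q+2.$$
By orthogonality, each triple occurs at least $m^{-3}(q-3)-2\sqrt q-2$ times. This is positive since $m^3\leq\sqrt q/8$ and $q>7$.

So (\ref{pex}) holds on all of $G^3$, and its left side is independent of $\alpha$. This means that
$$A(\alpha\zeta)-B(\alpha)=A(\zeta)-B(1)\qquad(\alpha,\zeta\in G).$$
Taking $\zeta=1$ gives $B-B(1)=A-A(1)$. Substituting back shows that $A-A(1)$ is a homomorphism $G\to\F$. It is zero because $\ell\nmid m$. Thus $A$ and $B$ are constant, and the same argument applies to $A'$ and $B'$.
\end{proof}

For $y\in Y$, let $\Psi(y)$ be the common value of $\Phi_P(\infty,y)$ at the points $P\neq\infty,\bar y$. The same relation determines the values at the two remaining points.

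\begin{lemma}\label{boundary}
There are $u,v\in\F$ such that for all $y\in Y$ and $P\in\PP^1(\F_q)$,
$$\Phi_P(\infty,y)=\Psi(y)+u\,\mathbf{1}_{P=\infty}+v\,\mathbf{1}_{P=\bar y}.$$
\end{lemma}
\begin{proof}
For each term of (\ref{quad}), call the difference between its value at $P$ and its constant value its \emph{defect} at $P$. The four constant values satisfy (\ref{quad}), as one sees by taking $P$ outside the four cusps. Hence so do the defects.

At $P=\infty$ the two edges through $z$ have no defect. So $(\infty,y)$ and $(\infty,y')$ have the same defect there. This holds for all pairs $y,y'$, and we call the common value $u$.

At $P=\bar y$ the two edges through $y'$ have no defect. So $(\infty,y)$ and $(z,y)$ have the same defect there. Since $\Delta(z,y)=1$, the edge $(z,y)$ is a $\Gamma$-translate of $(\infty,0)$. By (\ref{equiv}) its defect at $\bar y$ is the defect of $(\infty,0)$ at $0$, which we call $v$.
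\end{proof}

\subsection{Proof of Proposition \ref{rigid}}
For $\gamma\in\Gamma$ put
$$\psi_P(\gamma):=\Phi_P(0,\gamma0)-v\big(\mathbf{1}_{P=\overline{\gamma0}}-\mathbf{1}_{P=0}\big).$$
By (\ref{equiv}) we have the cocycle relation
$$\psi_P(\gamma\gamma')=\psi_P(\gamma)+\psi_{\gamma^{-1}P}(\gamma').$$
Hence the $\gamma$ for which $\psi_P(\gamma)$ is independent of $P$ form a subgroup. For $\gamma\in\Sigma$, Lemma \ref{boundary} gives $\psi_P(\gamma)=\Psi(\gamma0)-\Psi(0)$. So this subgroup is all of $\Gamma$, and $\psi:=\psi_P$ is a homomorphism $\Gamma\to\F$.

Let $\Gamma':=g_0^{-1}\Gamma g_0$. The group $\Gamma\cap\Gamma'$ consists of the elements of $\Gamma$ fixing $0\in\PP^1(\F_q)$. Taking $P=0$ we obtain
\begin{equation}\label{glue}
\psi(\gamma)=F(g_0\gamma0)-F(0)=\phi_F(g_0\gamma g_0^{-1})\qquad(\gamma\in\Gamma\cap\Gamma').
\end{equation}

Let $\widetilde\Gamma$ be the group of matrices in $\SL_2(\Z[1/q])$ congruent to $\sm1*01$ modulo $M$. It is dense in $\SL_2(\Q_q)$, so it is the amalgamated product of $\Gamma$ and $\Gamma'$ along their intersection \cite[II.1.4, Theorem 3]{Se2}. By (\ref{glue}) there is a homomorphism $\widetilde\Gamma\to\F$ restricting to $\psi$ on $\Gamma$ and to $\gamma\mapsto\phi_F(g_0\gamma g_0^{-1})$ on $\Gamma'$.

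Its kernel has finite index in $\SL_2(\Z[1/q])$. Every such subgroup contains a principal congruence subgroup of $\SL_2(\Z[1/q])$ \cite{Me,Se}. Let $M'$ be the level, which we take divisible by $M$. As $g_0$ normalizes this subgroup, $\phi_F$ vanishes on $\Gamma(M')$. Thus $F$ is Eisenstein. \qed

\section{Central values of multiplicative twists}\label{central}
\subsection{Proof of Theorem \ref{single}}
Take $C:=\ell C_0$. The index of $H$ is prime to $\ell$ because $q\not\equiv1\bmod\ell$. By Lemma \ref{scalar} and Proposition \ref{rigid} there is a good $c\leq C_0$ such that
$$b\mapsto\Big[\frac b{cq}+\frac1D\Big]=\Big[\frac{Db+cq}{Dcq}\Big]$$
is not $H$-invariant on $(\Z/cq\Z)^\times$.

Put $n:=Dcq$. This integer is squarefree and prime to $N$. Since $\ell$ is odd and $c$ is good, we also have $\ell\nmid\varphi(n)$. The map $b\mapsto Db+cq$ from $(\Z/cq\Z)^\times$ to $(\Z/n\Z)^\times$ commutes with $H$. Hence $b\mapsto[b/n]$ is not $H$-invariant on $(\Z/n\Z)^\times$.

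Either $w=0$ or $\ell\mid n$. In both cases
$$J_n(b)\equiv(-b)^w\,[b/n]\bmod\fl,$$
and the factor $(-b)^w$ is non-zero and $H$-invariant modulo $\fl$. So $J_n$ is not $H$-invariant modulo $\fl$.

Now reduce the inversion formula $J_n(b)=\varphi(n)^{-1}\sum_\chi\chi(b)S(\chi)$ modulo $\lambda$. It shows that $S(\chi)$ is a $\lambda$-adic unit for some $\chi$ modulo $n$ that is non-trivial on $H$. This $\chi$ has parity $\kappa$, and $q$ divides its conductor. All factors in (\ref{BS}) are $\lambda$-integral, so $\La(f,\chi^*)$ is a unit. \qed

\subsection{Primes $q$ for which $q-1$ has a very large prime factor}
For a prime $q$, let $p_1\geq p_2\geq\cdots$ be the prime factors of $q-1$ with multiplicity, followed by ones.

\begin{thm}[\cite{OA}]\label{PD}
Let $q$ be uniformly distributed among the odd primes up to $Q$. As $Q\to\infty$, every finite joint distribution of $(\log p_j/\log(q-1))_{j\geq1}$ converges to that of the Poisson--Dirichlet process $(V_j)_{j\geq1}$ with parameter one.
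\end{thm}

We use two standard properties of the limit: $V_1$ has density $1/t$ on $(1/2,1)$, and $\sum_jV_j=1$ almost surely.

Fix $0<\delta\leq1/20$. Let $\QQ$ be the set of primes $Q/\log Q<q\leq Q$ of the form
$$q=mp+1,\qquad p\text{ prime},\quad Q^\delta<m\leq Q^{2\delta}.$$
For large $Q$ this representation is unique, and
\begin{equation}\label{sizes}
m\leq q^{1/6}/2,\qquad Q^{1-3\delta}\leq p\leq Q^{1-\delta}.
\end{equation}

\begin{lemma}\label{primes}
The following hold as $Q\to\infty$.
\begin{enumerate}[(i)]
\item $\#\QQ\sim\rho\,Q/\log Q$, where $\rho:=\int_{1-2\delta}^{1-\delta}dt/t\geq\delta$.
\item For a fixed odd prime $\ell$, the proportion of $q\in\QQ$ with $q\equiv1\bmod\ell$ is at most $5/(\ell-1)+o(1)$.
\item If $\mathcal{E}$ has upper density at most $\eta$ in the primes, then the proportion of $q\in\QQ$ with $p\in\mathcal{E}$ is at most $2\eta\delta^{-2}+o(1)$.
\end{enumerate}
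\end{lemma}
\begin{proof}
Part (i) follows from Theorem \ref{PD}.

For (ii) we use the sieve bound \cite[Theorem 3.12]{HaRi}. Uniformly in even $m$, the number of primes $p\leq y$ with $mp+1$ prime is at most $(4+o(1))\mathfrak{S}(m)y/\log^2y$, where
$$\mathfrak{S}(m):=\prod_{t\mid m}\frac t{t-1}\prod_{t\nmid m}\Big(1-\frac1{(t-1)^2}\Big)$$
and $t$ runs over the primes. Note that $\mathfrak{S}(m)=0$ for odd $m$. Each local factor has mean one, and the standard mean value computation gives $\sum_{m\leq y,\,\ell\mid m}\mathfrak{S}(m)\sim y/(\ell-1)$. By partial summation, the number of $q\in\QQ$ with $\ell\mid m$ is at most
$$\frac{4+o(1)}{\ell-1}\,\frac Q{\log Q}\int_{1-2\delta}^{1-\delta}\frac{dt}{t^2}
\leq\frac{4+o(1)}{(\ell-1)(1-2\delta)}\,\#\QQ.$$
This gives (ii), since $4/(1-2\delta)<5$.

For (iii), the Brun--Titchmarsh inequality bounds the number of such $q$ by
$$\sum_{\substack{p\in\mathcal{E}\\ Q^{1/2}<p\leq Q^{1-\delta}}}\frac{2Q}{(p-1)\log(Q/p)}\leq\frac{2Q}{\delta\log Q}\big(\eta\log2+o(1)\big).$$
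Now compare with (i).
\end{proof}

\subsection{Counting conjugates}
Write $\ord_p(\ell)$ for the multiplicative order of $\ell$ modulo $p$.

\begin{lemma}\label{orbit}
Let $Q$ be large and let $q=mp+1\in\QQ$ with $q\not\equiv1\bmod\ell$. Consider the $\chi\in\mathcal{F}(CQ)$ whose conductor has largest prime factor $q$ and whose component at $q$ has order divisible by $p$.
\begin{enumerate}[(i)]
\item For at least $(p-1)/[K:\Q]$ of them, $\La(f,\chi)$ is a unit at some prime above $\fl$.
\item For at least $\ord_p(\ell)/[K:\Q]$ of them, $\La(f,\chi)$ is a $\lambda$-adic unit.
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{sizes}) we may apply Theorem \ref{single} to the subgroup $H$ of order $p$. This gives one such $\chi$ with $\La(f,\chi)$ a $\lambda$-adic unit. It has at least $[K(\mu_p):K]\geq(p-1)/[K:\Q]$ conjugates over $K$, so (i) follows from (\ref{galois}).

The decomposition group of $\lambda$ over $K$ preserves $\lambda$-adic units. It contains an element acting on $\mu_p$ as the $\#\F$-th power. The orbit of $\chi$ under this group therefore has at least $\ord_p(\ell)/[\F:\F_\ell]$ elements, which proves (ii).
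\end{proof}

Different primes $q$ give different characters in this lemma.

\begin{proof}[Proof of Theorem \ref{main}]
Take $Q=X/C$. Since $\ell\geq7$, Lemma \ref{primes}(ii) shows that a proportion at least $1/6-o(1)$ of the $q\in\QQ$ satisfy $q\not\equiv1\bmod\ell$. Summing Lemma \ref{orbit}(i) over these primes gives $\gg_\delta Q^{2-3\delta}/\log Q$ characters. Take $\delta<\eps/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{place}(i) and (ii)]
A prime with $\ord_p(\ell)\leq y$ divides $\prod_{j\leq y}(\ell^j-1)$, so there are $O(y^2)$ of them. Hence the primes with $\ord_p(\ell)\leq p^{1/2-\delta}$ have density zero. Under the Generalized Riemann Hypothesis, so do those with $\ord_p(\ell)\leq p^{1-\delta}$ \cite{ErMu}.

By Lemma \ref{primes}(iii), discarding these $p$ removes $o(\#\QQ)$ primes $q$. Now argue as in the proof of Theorem \ref{main}, using Lemma \ref{orbit}(ii), and take $\delta$ small.
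\end{proof}

Part (iii) replaces the Riemann Hypothesis by an argument in the style of Matthews \cite{Mat} and of Gupta and Murty \cite{GuMu}.

\begin{lemma}\label{artin}
For $\delta,\eta\in(0,1)$ there is an integer $\nu$ with the following property. For any distinct primes $\ell_1,\ldots,\ell_\nu$, the primes $p$ such that every $\ell_i$ generates a subgroup of $\F_p^\times$ of index greater than $p^{2\delta}$ have upper density at most $\eta$.
\end{lemma}
\begin{proof}
Choose $j_0$ so that $V_1+\cdots+V_{j_0}\leq1-\delta$ has probability at most $\eta$. Put $h:=\lceil j_0/\delta\rceil$ and $\nu:=j_0h$. By Theorem \ref{PD}, outside a set of upper density at most $\eta$ we have $p-1=s\,p_1\cdots p_{j_0}$ with $s\leq p^\delta$.

For such $p$, every divisor of $p-1$ exceeding $p^{2\delta}$ is divisible by some $p_j>p^{\delta/j_0}$ with $j\leq j_0$. If all $\nu$ indices exceed $p^{2\delta}$, then $h$ of them share such a $p_j$. The corresponding $h$ primes $\ell_i$ generate a subgroup of order at most $p^{1-\delta/j_0}$.

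Suppose that $h$ fixed primes generate a subgroup of order at most $U$ modulo $p$. By the pigeonhole principle, $p$ divides the numerator of $\prod_i\ell_i^{e_i}-1$ for some non-zero integer vector with $|e_i|\leq U^{1/h}$. There are $O(U)$ such numerators. Each is non-zero and has $O(U^{1/h})$ prime factors.

So the number of remaining $p\leq y$ is $O(y^{(1-\delta/j_0)(1+1/h)})$, and this exponent is less than $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{place}(iii)]
Take $\delta\leq\min(\eps/6,1/20)$ and $\eta=\delta^2/8$, and let $\nu$ be as in Lemma \ref{artin}. Suppose that the claim fails. Then there are distinct primes $\ell_1,\ldots,\ell_\nu>10\nu+1$ and places $\lambda_i\mid\ell_i$, lying above admissible primes, such that $\mathcal{N}_{\lambda_i}(X)<X^{2-\eps}$ for all $i$ and all large $X$.

Put $Q=X/\max_iC(N,\ell_i)$. By Lemma \ref{primes}(ii), a proportion at most $1/2+o(1)$ of the $q\in\QQ$ are congruent to $1$ modulo some $\ell_i$. By Lemma \ref{primes}(iii), a proportion at most $1/4+o(1)$ have $p$ in the exceptional set of Lemma \ref{artin}.

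For each remaining $q$ there is an $i$ with $\ord_p(\ell_i)\geq(p-1)p^{-2\delta}$. Lemma \ref{orbit}(ii) and (\ref{sizes}) now give
$$\sum_{i=1}^\nu\mathcal{N}_{\lambda_i}(X)\gg\frac{Q^{1+(1-3\delta)(1-2\delta)}}{\log Q}\gg X^{2-5\delta}.$$
This is a contradiction for large $X$.
\end{proof}

\section{Application to $\ell$-adic $L$-functions}\label{application}
\begin{proof}[Proof of Corollary \ref{iwasawa}]
Let $\alpha$ be the unit root of $x^2-a_f(\ell)x+\ell^{k-1}$. Its reduction lies in $\F^\times$. By the interpolation formula \cite[I.14]{MTT}, the value of $\mathcal{L}_\lambda(f,\chi)$ at the central point is a unit multiple of
$$\Big(1-\frac{\ell^w\chi(\ell)}\alpha\Big)\Big(1-\frac{\ell^w\overline\chi(\ell)}\alpha\Big)\La(f,\chi).$$
An integral power series taking a unit value on the open unit disc is a unit. So it suffices to check that the two Euler factors are units for the characters constructed in the proof of Theorem \ref{place}(i) and (ii). This is clear if $w>0$.

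Let $w=0$, so that the conductors are prime to $\ell$. Discard the $O(Q^{4\delta})$ primes $q$ with $\ord_q(\ell)\leq Q^{2\delta}$, which does not affect the count. For the other primes, $\ell^m$ has order $p$ modulo $q$. The component of $\chi$ at $q$ is faithful on the subgroup of order $p$, and its other components have order less than $C<p$. Hence $\chi(\ell)$ has order divisible by $p$, and so does its reduction modulo $\lambda$. Once $p>\#\F$, this reduction lies outside $\F$, and both Euler factors are units.
\end{proof}

\end{document}
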